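# Invariant subvarieties of rank greater than half the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $GL^+(2,\mathbb R)$-orbit closures of genus $g$ translation surfaces whose rank exceeds $g/2$. This proves the Almost High Rank Conjecture of Apisa and Wright. The bound is sharp.

## 1. Introduction

An *invariant subvariety* is a $GL^+(2,\mathbb R)$-orbit closure $\mathcal M$ in a stratum of Abelian differentials. It is algebraic and locally linear in period coordinates [EM, EMM, F2]. Let $T\mathcal M\subset H^1(X,\Sigma;\mathbb C)$ be its tangent space at $(X,\omega)$, and let $p$ be the projection to absolute cohomology. The *rank* of $\mathcal M$ is $r=\frac12\dim p(T\mathcal M)$. A *hyperelliptic locus* is the locus of holonomy double covers of a genus zero stratum of quadratic differentials.

Mirzakhani and Wright proved that if $r=g$, then $\mathcal M$ is a component of a stratum or a hyperelliptic locus [MW18]. The best previous classification valid in all strata is due to Apisa and Wright [AW, Theorem 1.1]: if $\mathcal M$ has *high rank*, meaning $r\ge g/2+1$, then it is of type (A) or (B) below. They conjectured the answer for $r=(g+1)/2$ [AW, Conjecture 1.2].

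That conjecture was known in genus three [NW, ANW, AN16, AN20], in hyperelliptic components [Ap18], and in $\mathcal H(2g-2)$ [AW, Corollary 7.3]. Recent related work classifies rank two subvarieties of $\mathcal H(6)$ [SY] and gives inequalities between rank and rel [Y]. We prove the conjecture in general.

**Theorem 1.** *Let $\mathcal M$ be an invariant subvariety of surfaces of genus $g\ge2$ without marked points. Then $\operatorname{rank}(\mathcal M)>g/2$ if and only if $\mathcal M$ is one of the following:*

- **(A)** *a component of a stratum;*
- **(B)** *the locus of holonomy double covers of a component of a stratum of quadratic differentials with at least four singularities of odd order;*
- **(C)** *a component of the locus of unbranched double covers of a component of a stratum of Abelian differentials;*
- **(D)** *a component of the locus of unbranched double covers of a hyperelliptic locus.*

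The "if" direction follows from Riemann–Hurwitz. What is new is the "only if" direction for $g=2r-1$ and $r\ge3$. The theorem is sharp: at $r=g/2$ there are orbit closures that do not come from strata by covering constructions, such as the Gothic locus of rank two in genus four [MMW]. The theorem also shows that in genus at most five every invariant subvariety of rank at least three is trivial, in the sense of [AW, Question 1.3].

The proof is by induction, using the degenerations constructed in [AW]. We carry a lattice property through the induction: *the symplectic reflection in $p(T\mathcal M)$ preserves $H^1(X;\mathbb Z)$*. Section 3 shows, using the Torelli theorem and logarithmic differentials, that this property implies the classification. Sections 4 and 5 establish the property with and without rel.

## 2. Background

Boundary subvarieties may have marked points, and $\mathcal F(\mathcal N)$ denotes $\mathcal N$ with these forgotten. The set $\Sigma$ of *singularities* consists of the zeros and marked points. A marked point is *free* if it can be moved while the rest of the surface is fixed. *Rel vectors* are the elements of $T\mathcal M\cap\ker p$. At a self-crossing of $\mathcal M$ we fix a branch. Put $P=p(T\mathcal M)$.

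Cylinders or saddle connections are *$\mathcal M$-parallel* if their periods are real multiples of each other as functionals on $T\mathcal M$. A *class* is a maximal set of $\mathcal M$-parallel cylinders. A cylinder $C$ has height $h_C$, core curve $\gamma_C$ and dual class $\gamma_C^*\in H^1(X,\Sigma)$. Parallel core curves are oriented consistently.

We use the following results.

**(Q1) Hodge theory.** The space $P$ is symplectic [AEM] and is a sub-Hodge structure [F1]. If a holomorphic form has absolute class in $P$, then its relative class lies in $T\mathcal M$ ([F2, Theorem 4.2]; see [Y, Lemma 2.1] for this formulation). If $r>g/2$, then $T\mathcal M$ is defined over $\mathbb Q$ [W14].

**(Q2) Cylinders.** For each class $\mathbf C$, the vector $\sigma_{\mathbf C}=\sum_{C\in\mathbf C}h_C\gamma_C^*$ lies in $T\mathcal M$ [W15]. Suppose $\mathcal M$ has no rel. Then the multiples of $\sigma_{\mathbf C}$ are the only combinations of these $\gamma_C^*$ in $T\mathcal M$, and the moduli in $\mathbf C$ have rational ratios [MW17, Theorem 1.5, Corollary 1.6].

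**(Q3) Boundary** ([MW17, CW], [AW, §3]). Suppose surfaces $X$ in $\mathcal M$ degenerate to $X'$ in the WYSIWYG partial compactification. There is a collapse map, with connected fibres, from $X$ to $X'$ with some singularities identified. We call a maximal set of identified singularities a *cluster*. The *vanishing cycles* form the kernel of $H_1(X,\Sigma)\to H_1(X',\Sigma')$.

The surface $X'$ lies in an invariant subvariety $\mathcal M'$ whose tangent space is the annihilator in $T\mathcal M$ of the vanishing cycles. This identification respects intersection forms.

Suppose $\mathcal M'$ is *prime*, that is, not a product. Then for each component $X'_i$ of $X'$, the map $p(T\mathcal M')\to H^1(X'_i)$ is injective, and the projection of $\mathcal M'$ to that factor is dense in an invariant subvariety of the same rank. In particular, each $X_i'$ has genus at least $\operatorname{rank}\mathcal M'$.

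**(Q4) Geminal subvarieties.** A subvariety is *geminal* if every cylinder either can be deformed on its own or has a *twin*. A twin is a parallel cylinder, isometric to it on all nearby surfaces, such that the two can be deformed together. A *quadratic double* is the locus of holonomy double covers of a component of a quadratic stratum, with marked points that are invariant under the involution and otherwise unconstrained.

Strata and quadratic doubles are geminal. So are loci of type (C) with marked points that are invariant under the deck involution and otherwise unconstrained. Conversely, a geminal subvariety of rank at least two is a component of a stratum, is a quadratic double, or consists of nontrivial translation covers [AW22, Theorem 1.1].

**(Q5) Marked points** ([Ap20, AW21]; see the proof of [AW, Theorem 2.8]). Let $\mathcal N$ have rank at least two.

- If $\mathcal F(\mathcal N)$ is a non-hyperelliptic component of a stratum, then all marked points are free.
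- Suppose $\mathcal F(\mathcal N)$ is a hyperelliptic locus, or the quadratic double of a non-hyperelliptic component. If no marked point is free, then $\mathcal N$ is a quadratic double.

In particular, a high rank subvariety without free marked points is a component of a stratum or a quadratic double.

**Lemma 2.** *Let $\mathcal M$ have no marked points and $2r>g\ge2$. If a surface with dense orbit in $\mathcal M$ is a nontrivial translation cover, then $\mathcal M$ is of type (C) or (D).*

*Proof.* Let the cover have degree $d$ and base of genus $h$. The orbit closure of the base has rank $r$, so $h\ge r\ge2$. Then
$$2g-2\ge d(2h-2)\ge 4r-4\ge 2g-2.$$
Hence $d=2$, the cover is unbranched, and $h=r$. Now apply [MW18] to the base. ∎

## 3. Half-integrality

Regard $P$ as a subspace of $H_1(X;\mathbb C)$ by Poincaré duality, and let $\pi$ be the projection onto $P$ along $P^\perp$. Define
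$$\{a,b\}=\pi a\cdot\pi b=\pi a\cdot b .$$
This is the dual symplectic form on $P^*$, evaluated on the period functionals of $a$ and $b$. It depends only on those functionals, so it is also defined for relative classes that annihilate all rel vectors.

If $\gamma$ is a core curve of a class $\mathbf C$, then (Q2) gives $p(\sigma_{\mathbf C})=\sum h_C\,\pi\gamma_C$. Hence
$$p(\sigma_{\mathbf C})\ \text{ is a nonzero multiple of }\ \pi\gamma. \tag{1}$$

Call $\mathcal M$ *half-integral* if $\{a,b\}\in\frac12\mathbb Z$ for all $a,b\in H_1(X;\mathbb Z)$. Equivalently, $2\pi$ preserves $H_1(X;\mathbb Z)$. This condition depends neither on the point of $\mathcal M$ nor on marked points.

All loci (A)–(D) are half-integral. In case (A), $2\pi=2$. In case (B), $2\pi=1-j$, where $j$ is the holonomy involution. In cases (C) and (D), $2\pi=1+\tau$, where $\tau$ is the deck involution.

**Proposition 3.** *Let $\mathcal M$ be half-integral, without marked points, with $g=2r-1$ and $r\ge3$. Then $\mathcal M$ is of type (B), (C) or (D).*

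*Proof.* Let $(X,\omega)$ have dense orbit. By (Q1), $2\pi-1$ is an involution of the principally polarized Jacobian. By the Torelli theorem it equals $\pm j^*$ for an involution $j$ of $X$. If $j^*\omega=\omega$, we are done by Lemma 2.

So assume $j^*\omega=-\omega$. Then $P$ is the anti-invariant part $H^1(X)^-$. The quotient $Q=X/j$ has genus $h=r-1\ge2$, so $g=2h+1$ and $j$ has four fixed points. The differential $\omega^2$ descends to a quadratic differential $q$ on $Q$. Thus $\mathcal M$ lies in a locus of type (B), whose tangent space is $H^1(X,\Sigma)^-$. Let $e$ be the codimension, and assume $e\ge1$.

We show that $Q$ has a hyperelliptic involution $\iota$ with $\iota^*q=q$. Then $X$ is a translation double cover of the holonomy cover of $(Q,q)/\iota$, and Lemma 2 finishes the proof.

Let $V$ and $W$ be the spaces of anti-invariant and invariant holomorphic forms. They have dimensions $h+1$ and $h$. Put $L=V/\omega$, a space of meromorphic functions.

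*Step 1: logarithmic differentials.* The annihilator of $T\mathcal M$ in $H_1(X,\Sigma)^-$ has a basis of integral classes $\delta_1,\dots,\delta_e$. Their boundaries are independent, because $P=H^1(X)^-$. Forms in $V$ integrate to zero over $\delta_i$ by (Q1), and forms in $W$ do so by parity. By Abel's theorem, $\partial\delta_i=\operatorname{div}F_i$ for a meromorphic function $F_i$. This holds on all nearby surfaces in $\mathcal M$.

Let $E$ be the $e$-dimensional span of the anti-invariant forms $d\log F_i$. We claim that the span of products satisfies
$$L\cdot E=E\oplus d(W/\omega). \tag{2}$$
The computation that follows is a logarithmic analogue of variational computations in [KW, Y].

Take a smooth path in $\mathcal M$ with tangent vector $v$. Trivialize the family of surfaces so that $\omega_t$ is independent of $t$ near $\Sigma$. Then $\dot\omega$ is a closed form with compact support in $X\setminus\Sigma$, and it represents $v$. For $\theta=d\log F_i$ we have $\dot\theta=d\psi$, where $\psi=\dot F_i/F_i$ is smooth on $X$. Differentiating $\omega_t\wedge\theta_t=0$ gives $\dot\omega\wedge\theta=-\omega\wedge d\psi$. So for $\alpha\in V$,
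$$\int_X\dot\omega\wedge\frac{\alpha}{\omega}\,\theta=-\int_X\alpha\wedge d\psi=0 .$$

Thus $L\cdot E$ maps into the annihilator of $T\mathcal M$ in $H^1(X\setminus\Sigma)^-$. This annihilator has dimension $e$. It equals the image of $E\subset L\cdot E$, because residues show that $E$ injects. So each element of $L\cdot E$ has the form $\theta'+d\varphi$, with $\theta'\in E$ and $\varphi$ meromorphic and anti-invariant. Comparing pole orders shows that $\varphi\omega$ is holomorphic, so $\varphi\in W/\omega$.

This proves "$\subset$" in (2). The right side has dimension $e+h$. Counting orders of vanishing at a point gives Hopf's inequality $\dim L\cdot E\ge\dim L+\dim E-1=e+h$. This proves (2).

*Step 2: the case $e\ge2$.* Let $E_2\subset E$ be the plane of forms with the two highest orders of vanishing at some point. Counting orders gives $\dim L\cdot E\ge\dim L\cdot E_2+e-2$, so $\dim L\cdot E_2\le h+2$.

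Let $f$ be the ratio of two independent elements of $E_2$. It is nonconstant and $j$-invariant, and $\{u\in L:fu\in L\}$ has codimension at most one in $L$. Iterating, we find $u\neq0$ with $u,fu,\dots,f^hu\in L$. Therefore
$$V=\alpha_0\langle1,f,\dots,f^h\rangle,\qquad \alpha_0=u\omega .$$

Let $\Delta$ be the polar divisor of $f$ on $X$. Then $\operatorname{div}\alpha_0\ge h\Delta$ and $\deg\operatorname{div}\alpha_0=4h$. Since $Q$ is not rational, $f$ has degree exactly two on $Q$, and $\operatorname{div}\alpha_0=h\Delta$. So $Q$ is hyperelliptic; let $\iota$ be its involution.

There is $\beta_0\in W$ whose divisor is $(h-1)\Delta$ plus the fixed points of $j$. The function $(\beta_0/\alpha_0)^2$ descends to $Q$, with poles bounded by twice those of $f$. Since $h\ge2$, it is a polynomial in $f$. As $\beta_0^2$ is $\iota$-invariant, so is $\alpha_0^2$. Finally, $\omega/\alpha_0$ is a polynomial in $f$, so $\iota^*q=q$.

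*Step 3: the case $e=1$.* Write $E=\mathbb C\theta$. By (2), $d(\beta/\omega)\in L\theta$ for every $\beta\in W$.

Let $x$ be a zero of $\omega$ or a fixed point of $j$, and put $m=\operatorname{ord}_x\omega$. Choose $\beta\in W$ of minimal order $k$ at $x$. If $x$ is fixed, then $k=1$ and $m$ is even. Otherwise $k=0<m$. In both cases $k\ne m$, so
$$k-m-1=\operatorname{ord}_x d(\beta/\omega)\ge\operatorname{ord}_x\theta-m .$$
Hence $\theta$ does not vanish at $x$.

Now let $x$ be a zero of $\theta$. By the above, $L$ is regular at $x$ and $X\to Q$ is unramified there. So every $d(\beta/\omega)$ vanishes at $x$, and the canonical map of $Q$ ramifies at the image of $x$. Thus $Q$ is hyperelliptic and this image is a Weierstrass point. Taking $\beta$ of order two at $x$ shows that $x$ is a simple zero of $\theta$.

Next take $\beta(x)\ne0$, and a coordinate $\zeta$ with $\iota^*\zeta=-\zeta$. The function $\beta/d\zeta$ is even and $d(\beta/\omega)$ vanishes at $x$. So $\omega/d\zeta$ has no linear term, and $q-\iota^*q$ vanishes to order at least three.

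The form $\theta$ has at least two poles, hence at least $2g=4h+2$ zeros. These lie over at least $2h+1$ points of $Q$. So $q-\iota^*q$ has at least $6h+3$ zeros. It has at most eight poles, all simple, so if it were nonzero it would have at most $4h+4$ zeros. Hence $\iota^*q=q$. ∎

**The induction.** We prove Theorem 1 by induction on $\dim\mathcal M$. The case $g\le2r-2$ is [AW, Theorem 1.1]. The case $(g,r)=(3,2)$ is the classification completed in [AN20]: such a subvariety is a Prym locus, which has type (B), or a locus of unbranched double covers of a genus two stratum.

From now on, $\mathcal M$ has no marked points, $g=2r-1$, $r\ge3$, and Theorem 1 holds in smaller dimension. In particular, a boundary subvariety of connected surfaces is half-integral whenever its rank exceeds half its genus. By Proposition 3, **it suffices to show that $\mathcal M$ is half-integral.**

## 4. The case with rel

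Call a surface in $\mathcal M$ *general* if its parallel saddle connections are $\mathcal M$-parallel, and its parallel cylinders of equal height have equal height on all nearby surfaces. General surfaces are dense, because locally they contain the complement of countably many proper real-analytic subsets. On a general surface every class is generic in the sense of [AW], by [AW, Lemma 4.17].

A *degeneration* of a class $\mathbf C$ deforms the surface along a vector $v=\sum_{C\in\mathbf C} a_C\gamma_C^*\in T\mathcal M$ until a set $\mathbf C_v$ of cylinders reaches height zero. One requires that some saddle connection shrinks to a point and that $\overline{\mathbf C_v}\ne X$. The degeneration is *typical* if the heights in $\mathbf C_v$ have locally constant ratios on $\mathcal M$. We use three further results.

**(Q6)** [AW, Lemmas 6.5, 9.1, 11.2, 11.4, 11.6]. Let $\mathbf C$ be a class on a general surface. Suppose some rel vector is nonzero on a cross curve of one of its cylinders. Then $\mathbf C$ has a typical degeneration. For every typical degeneration of $\mathbf C$, the boundary subvariety $\mathcal M'$ is prime, has rank $r$, and has no free marked points. The saddle connections onto which $\mathbf C_v$ collapses are $\mathcal M'$-parallel.

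**(Q7)** [AW, Lemma 12.4]. Let $\mathcal M'$ be a high rank quadratic double. If the boundary saddle connections of a cylinder are all $\mathcal M'$-parallel, then one of its boundary components is a single saddle connection.

**(Q8)** [AW, Lemma 7.10]. There is a horizontally periodic surface in $\mathcal M$ on which every rel vector is a combination of the classes $\gamma_C^*$ of horizontal cylinders.

**Lemma 4.** *Let $X'\in\mathcal M'$ be a typical degeneration as in (Q6). If $\mathcal M$ is not half-integral, then $\mathcal M'$ is a high rank quadratic double and some cluster has at least three points.*

*Proof.* The surface $X'$ is connected, since each component has genus at least $r$. As the ranks agree, $T\mathcal M'$ projects onto $P$. So brackets of classes in $H_1(X;\mathbb Z)$ can be computed in $\mathcal M'$ from their images in $H_1(X',\Sigma';\mathbb Z)$. These images annihilate the rel vectors of $\mathcal M'$. They form the group generated by closed curves and by arcs joining points of the same cluster.

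If all clusters were single points, $\mathcal M$ would be half-integral because $\mathcal M'$ is. So some cluster has at least two points, and $X'$ has genus less than $g$. Thus $\mathcal M'$ has high rank, and by (Q5) it is a component of a stratum or a quadratic double.

In a stratum, no arc between distinct singularities annihilates all rel vectors. In a quadratic double with involution $j$, the rel vectors are the coboundaries of the $j$-odd functions on $\Sigma'$. So $\mathcal M'$ is a quadratic double, and each cluster with more than one point consists of fixed points of $j$.

Suppose all clusters have at most two points. Take as generators closed curves, together with one arc for each two-point cluster. A generator $a$ agrees on $T\mathcal M'$ with the anti-invariant absolute class $\frac12(a-ja)$. Hence
$$\{a,b\}=\tfrac14\,(a-ja)\cdot(b-jb).$$
Two distinct generators can be put in general position with no fixed point in common. Then $j$ acts freely on the intersection points of $a-ja$ and $b-jb$, so the intersection number is even. Thus $\mathcal M$ is half-integral, a contradiction. ∎

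**Proposition 5.** *If $\mathcal M$ has rel, then it is half-integral.*

*Proof.* Suppose not. By (Q8), write a nonzero rel vector as $\rho=\sum c_C\gamma_C^*$ over horizontal cylinders. Perturb to a general surface $X$. By (1), the core curves in this sum have pairwise zero brackets. By (1) again, their classes on $X$ are pairwise equal or disjoint, since all crossings between two classes have the same sign.

Choose a cylinder with nonzero coefficient, and let $X'\in\mathcal M'$ be a typical degeneration of its class $\mathbf C$. Some cylinder $D$ with $c_D\ne0$ lies outside $\mathbf C_v$. Otherwise, as height ratios in $\mathbf C_v$ are constant, $\rho$ would be a multiple of $\sum_{\mathbf C_v}h_C\gamma_C^*$, which is not a rel vector.

Let $\mathbf D$ be the class of $D$. The cylinder $D$ persists on $X'$, and by (Q6) its boundary saddle connections there are $\mathcal M'$-parallel. By Lemma 4, $\mathcal M'$ is a high rank quadratic double. Let $D'=jD$, which may equal $D$.

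We check that $D'$ comes from a cylinder of $\mathbf D$. If $\mathbf D=\mathbf C$, this holds because $D'$ is parallel to the collapsed cylinders and $X$ is general. If $\mathbf D\neq\mathbf C$, it holds because $\sigma_{\mathbf D}\in T\mathcal M'$ must change the heights of $D$ and $D'$ equally.

So on $X$ the cylinders $D$ and $D'$ have equal circumference, and
$$w=\gamma_D^*+\gamma_{D'}^*\in T\mathcal M'\subset T\mathcal M .$$
Degeneration can only subdivide their boundary saddle connections. By (Q7), each therefore has on $X$ a boundary component that is a single saddle connection. Choose one for each, and call it the *simple side*.

Now degenerate $X$ along the complex multiple of $w$ that shrinks a cross curve of whichever of $D,D'$ has smaller height. This degeneration is typical because $X$ is general, and (Q6) applies because $c_D\ne0$.

A shrinking saddle connection crosses a collapsing cylinder, so it meets the simple side $s$ of that cylinder. It cannot pass through the interior of $s$. If it did, the other side of $s$ would also be a collapsing cylinder of circumference $|s|$, and the endpoint of $s$ would have cone angle $2\pi$. So it ends at the unique corner of the simple side. Its direction is prescribed, so at most two saddle connections shrink.

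None of them is closed, since a closed one would annihilate $T\mathcal M'$, hence $P$, hence $[\omega]$. A connected graph with at most two edges and no closed edge has a regular neighbourhood with at most two boundary circles. So every cluster of this second degeneration has at most two points. This contradicts Lemma 4. ∎

## 5. The case without rel

Assume now that $\mathcal M$ has no rel. If it is geminal, we are done by (Q4) and Lemma 2. So assume it is not geminal.

Given a class $\mathbf C$, we may replace the surface by a deformation along which $\mathbf C$ persists. By (Q2), this does not change the ratios of heights or circumferences in $\mathbf C$. Say that $\mathbf C$ *survives* in a boundary subvariety $\mathcal M'$ if its cylinders persist on the limit surface and $\sigma_{\mathbf C}\in T\mathcal M'$. We use two more results.

**(Q9)** [AW, Theorem 10.1, Lemma 10.3, Corollaries 4.26 and 6.13]. Every class survives in some prime boundary subvariety of rank $r-1$ and genus at most $g-2$ that has no free marked points.

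**(Q10) Double degenerations** [AW, §6, Theorem 8.1, Lemmas 10.3 and 10.6, Corollary 10.7]. Given a class $\mathbf C$, one can arrange that the surface $X$ has a horizontal class $\mathbf D$ with the following properties.

- $\mathbf D$ has at least two cylinders, and all horizontal saddle connections are $\mathcal M$-parallel. We write $\widehat{\mathbf D}$ for the union of $\mathbf D$ and these saddle connections.
- Collapsing $\mathbf D$ vertically degenerates $X$ to a surface $X_v$. There is a real vector $\eta\in T\mathcal M$ that is a rel vector at $X_v$ and equals the holonomy on every horizontal saddle connection.
- As $t\to1$, the path $X_v-t\eta$ converges to a surface $Y$. It lies in a prime boundary subvariety $\mathcal N$ of rank $r-1$, with no rel, in which $\mathbf C$ survives.
- $T\mathcal N$ is the annihilator in $T\mathcal M$ of the saddle connections in $\widehat{\mathbf D}$.

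In [AW], Lemma 10.6 and Corollary 10.7 appear within one case of a proof, but their proofs do not use the case hypothesis.

### 5.1. Certificates

The use of a surviving class to certify that a boundary subvariety is not geminal comes from [AW].

**Lemma 6.** *Suppose $\mathbf C$ survives in a prime boundary subvariety $\mathcal M'$ of rank $r-1$ and genus at most $g-2$, without free marked points. Then either $\mathcal F(\mathcal M')$ has type (D), or $\mathbf C$ consists of one cylinder or of two isometric cylinders. In both cases the cylinders of $\mathbf C$ have equal circumference.*

*Proof.* The surfaces in $\mathcal M'$ are connected, since $2(r-1)>g-2$. By induction, $\mathcal F(\mathcal M')$ has one of the types (A)–(D).

Suppose it does not have type (D). Then the underlying component in case (B) or (C) is not hyperelliptic. In cases (A) and (B), $\mathcal M'$ is geminal by (Q5). In case (C), the marked points project to free points, so they come in conjugate pairs, and again $\mathcal M'$ is geminal.

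The vector $\sigma_{\mathbf C}$ must deform twins equally. So if $C\in\mathbf C$ has a twin $C'$ in $\mathcal M'$, then $C'\in\mathbf C$ and $h_{C'}=h_C$. Either $\gamma_C^*$ or $\gamma_C^*+\gamma_{C'}^*$ lies in $T\mathcal M'\subset T\mathcal M$. By (Q2), $\mathbf C=\{C\}$ or $\mathbf C=\{C,C'\}$. Ratios of circumferences in $\mathbf C$ are given by linear relations on $T\mathcal M$, so they can be read off in $\mathcal M'$. In particular, $C$ and $C'$ are isometric.

In type (D), the core curves of $\mathbf C$ cover simple closed geodesics on the base. These have proportional homology classes because the base has full rank. Being primitive, they are homologous. So they have the same length and the same monodromy, and their lifts have equal length. ∎

By (Q9) and Lemma 6,
$$\text{any two cylinders in the same class of }\mathcal M\text{ have equal circumference.}\tag{3}$$

Since $\mathcal M$ is not geminal, (Q2) gives a class $\mathbf C$ that is neither one cylinder nor two isometric cylinders. Fix it, and apply (Q10).

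### 5.2. Structure of the double degeneration

Let $S$ be a regular neighbourhood of $\widehat{\mathbf D}$. Topologically, $Y$ is obtained by capping the boundary circles of $X\setminus S$. Let $N\subset Y$ be the set of centres of the caps. The singularities of $Y$ are the points of $N$ and the zeros of $X$ outside $\widehat{\mathbf D}$. In particular, all marked points of $Y$ lie in $N$.

Put $U=\langle\sigma_{\mathbf D},\eta\rangle$. Evaluating on a core curve and a cross curve of $\mathbf D$ shows that $T\mathcal M=T\mathcal N\oplus U$.

**Lemma 7.**

1. *The space $p(U)$ is spanned by cycles in $S$.*
2. *The space $U$ vanishes on every path that joins two zeros and avoids $\overline{\mathbf D}$.*
3. *Every component of $S$ has positive genus.*

*Proof.* As a rel vector at $X_v$, the class $\eta$ is dual to a combination of small loops around the singularities of $X_v$. On $X$, each such loop is contractible or homotopic into $\overline{\mathbf D}$. This proves 1.

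Let $X_t$ be the path from $X$ to $X_v$. Each of these loops is the core of an annulus in $X_t$ whose modulus tends to infinity. So the Hodge norm of $p(\eta)$ on $X_t$ tends to zero.

Write $p(\eta)=[\operatorname{Re}\alpha_t]$ with $\alpha_t$ holomorphic on $X_t$. By (Q1), the relative class of $\operatorname{Re}\alpha_t$ lies in $T\mathcal M$. As there is no rel, that class is $\eta$. A path avoiding $\overline{\mathbf D}$ has a neighbourhood that does not change with $t$. On it, $\alpha_t\to0$ in $L^2$, hence locally uniformly. So $\eta$ vanishes on the path. So does $\sigma_{\mathbf D}$, which proves 2.

Since $\eta$ is nonzero on every horizontal saddle connection, part 2 shows that every component of $S$ contains a cylinder of $\mathbf D$. The core curve of that cylinder has nonzero intersection with $p(\eta)$, which is a cycle in $S$. This proves 3. ∎

By part 1, $U$ is orthogonal to $T\mathcal N$, and closed curves in $X\setminus S$ annihilate $U$. Hence for such a curve $c$,
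$$\pi c\in p(T\mathcal N),\ \text{ and }\pi c\text{ is determined by the functional } c|_{T\mathcal N}. \tag{4}$$

**Undoing the degeneration.** On $X_v$, write $\eta$ as the coboundary of a real function $\lambda$ on the singularities. The *prongs* of $Y$ are the horizontal rays at its singularities. They correspond to the horizontal separatrices of $X_v$ that are not saddle connections. For a prong $\xi$, let $a(\xi)$ be $\pm\lambda$ evaluated at the origin of the corresponding separatrix, with sign $+$ if $\xi$ points to the right.

For consecutive prongs $\xi,\xi'$, the sum $a(\xi)+a(\xi')$ is the length of the boundary of $X\setminus\widehat{\mathbf D}$ between the two separatrices. This is because $\eta$ equals the holonomy on horizontal saddle connections. Let $\mu(x)$ be the average of $a$ over the prongs at a singularity $x$. Then
$$\mu(x)\ge0,\qquad \mu(x)>0\iff x\in N .$$

Cut a small disc around each singularity of $Y$ into half-discs along the prongs. Reglue the two half-discs adjacent to $\xi$ only beyond signed distance $\varepsilon a(\xi)$ from the centre. This leaves free segments of lengths $\varepsilon(a(\xi)+a(\xi'))$. Glue to them a copy of $\widehat{\mathbf D}$ scaled by $\varepsilon$, and call the result $Y[\varepsilon]$.

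This reverses the slit surgery of [AW, Lemma 6.3]. That is, $Y[\varepsilon]$ is $X_v-(1-\varepsilon)\eta$ with $\mathbf D$ reinserted at scale $\varepsilon$. The latter description makes sense for $0<\varepsilon\le1$ and gives $X$ at $\varepsilon=1$. The periods are $[\omega_Y]+\varepsilon u$, where $u=[\omega_X]-[\omega_Y]\in U$.

A path that starts in $\mathcal M$, and whose periods stay in the parallel transport of $T\mathcal M$, stays in $\mathcal M$. So $Y[\varepsilon]\in\mathcal M$. The surgery is local, so it can be carried along any path in $\mathcal N$ from $Y$ to a surface $Y'$. For small $\varepsilon$ this gives a surface $Y'[\varepsilon]$ with periods $[\omega_{Y'}]+\varepsilon u$, which for the same reason lies in $\mathcal M$.

The next lemma is an averaged form of the "overcollapsing" argument of [AW, §7]. A cylinder is *simple* if each boundary component is a single saddle connection.

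**Lemma 8.** *Let $C_1,\dots,C_k$ be $\mathcal N$-parallel simple cylinders on $Y'\in\mathcal N$. Suppose $C_i$ has height $h_i$ and boundary singularities $x_i,x_i'$. Then $(\mu(x_i)+\mu(x_i'))/h_i$ is independent of $i$.*

*Proof.* Rotate $Y'$ so that the cylinders are vertical. For small $\varepsilon$ and all real $t$, they persist on $(e^{it}Y')[\varepsilon]$. Their core curves annihilate $U$, so there they are $\mathcal M$-parallel and their circumferences are unchanged. By (Q2) and continuity, their height ratios are independent of $(t,\varepsilon)$. Letting $\varepsilon\to0$ shows that these are the ratios of the $h_i$.

For $t\in\pi\mathbb Z$, exactly one prong points into $C_i$ from each side, say $\xi_i$ and $\xi_i'$. The height after surgery is then $h_i-\varepsilon a(\xi_i)-\varepsilon a(\xi_i')$. So $(a(\xi_i)+a(\xi_i'))/h_i$ is independent of $i$. Increasing $t$ by $\pi$ replaces each of these prongs by the next one in cyclic order. Averaging over a common period proves the lemma. ∎

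Let $\Gamma$ be the dual graph of the decomposition of $X$ along $\partial S$. Writing $g(\cdot)$ for the sum of the genera of the components, we have
$$2r-1=g(Y)+g(S)+b_1(\Gamma). \tag{5}$$
Each component of $Y$ has genus at least $r-1$, so $Y$ has one or two components.

### 5.3. Two components

Suppose $Y=Y_1\sqcup Y_2$. By (5) and Lemma 7, each $Y_i$ has genus $r-1$, the surface $S$ is connected of genus one, and $\Gamma$ is a tree. So there is an orthogonal decomposition
$$H_1(X;\mathbb Z)=\Lambda_1\oplus\Lambda_2\oplus\Lambda_S,\qquad \Lambda_i=H_1(Y_i;\mathbb Z),\quad \Lambda_S\cong\mathbb Z^2 .$$
By Lemma 7, $p(U)=\Lambda_S\otimes\mathbb C$, so $\pi$ is the identity on $\Lambda_S$. By (Q3), $p(T\mathcal N)$ projects isomorphically to each $\Lambda_i\otimes\mathbb C$. Hence there is an isomorphism $\phi:\Lambda_1\otimes\mathbb C\to\Lambda_2\otimes\mathbb C$ characterized by $x-\phi x\in P^\perp$.

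After forgetting marked points, the first projection of $\mathcal N$ is dense in a component of a stratum or in a hyperelliptic locus [MW18]. Such a locus contains a surface consisting of one horizontal cylinder. For strata this is proved in [KZ]. For hyperelliptic loci, take a cylinder, fold one end in half, glue the other end around a planar tree with the required valences, and pass to the holonomy cover.

On a one-cylinder surface, core curves of cylinders generate integral homology. Indeed, take the horizontal core curve and, for each horizontal saddle connection, a segment joining the midpoints of its two copies. Being generated by core curves is an open condition. So there is $Y'\in\mathcal N$ on which finitely many core curves generate $\Lambda_1$.

Let $\gamma$ be one of them, and let $\mathbf E$ be its class on $Y'[\varepsilon]$. By (1) and (4), $\sigma_{\mathbf E}\in T\mathcal N$. So the core curves of $\mathbf E$ cross no saddle connection in $\widehat{\mathbf D}$, and each represents an element of $\Lambda_1$ or of $\Lambda_2$. By (3), they all have the same period functional, so each is homologous to $\gamma$ or to $\phi\gamma$. Thus
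$$p(\sigma_{\mathbf E})=m_1\gamma+m_2\,\phi\gamma,$$
where $m_1>0$ and $m_2\ge 0$ are total heights.

We have $m_2>0$, because $p(T\mathcal N)$ injects into $\Lambda_2\otimes\mathbb C$. So $\phi\gamma$ is represented by a core curve. Hence $\phi\Lambda_1\subset\Lambda_2$, and by symmetry $\phi\Lambda_1=\Lambda_2$.

Pairing $p(\sigma_{\mathbf E})$ with $x-\phi x$ gives
$$m_1\,(\gamma\cdot x)=m_2\,(\phi\gamma\cdot\phi x)\qquad\text{for all }x\in\Lambda_1 .$$
Since $\gamma$ and $\phi\gamma$ are primitive, $m_1\mathbb Z=m_2\mathbb Z$, so $m_1=m_2$. Therefore $\gamma+\phi\gamma\in P$, and
$$2\pi\gamma=2\pi\phi\gamma=\gamma+\phi\gamma .$$
Thus $\mathcal M$ is half-integral.

### 5.4. One component

Suppose $Y$ is connected. Let the components of $S$ have genera $g_i\ge1$ and $k_i$ boundary circles. By (5),
$$g-g(Y)=\sum_i(g_i+k_i-1).$$
If this were $1$, then $S$ would be a one-holed torus. The core curves of $\mathbf D$ would be isotopic, which is impossible for distinct cylinders on a surface without marked points. So $g(Y)\le g-2$.

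By Lemma 6 and the choice of $\mathbf C$, the locus $\mathcal F(\mathcal N)$ has type (D). Hence $g(Y)=2(r-1)-1=g-2$, and
$$1\le|N|=\sum k_i\le2 .$$
By Lemma 7(2), we may normalize $\lambda$ to vanish at the zeros outside $\widehat{\mathbf D}$. The surgery $Y'\mapsto Y'[\varepsilon]$ then takes place only near $N$.

**The quotient sphere.** The surface $Y$ is an unbranched double cover of a hyperelliptic surface $Z$ of genus $r-1$. Such a cover corresponds to a partition of the $2r$ branch points of $Z\to\mathbb P^1$ into nonempty sets $A,B$ of even size. The curve $Y$ is the fibre product of the double covers of $\mathbb P^1$ branched over $A$ and over $B$.

The deck group of $Y\to\mathbb P^1$ is $\{1,j_A,j_B,\tau\}$, where $Z=Y/\tau$ and $j_A,j_B$ negate $\omega_Y$. Each $x\in A\cup B$ has two preimages $x_1,x_2$, exchanged by $\tau$. They are fixed by $j_A$ if $x\in A$, and by $j_B$ if $x\in B$.

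The square of $\omega_Y$ descends to a quadratic differential on $\mathbb P^1$. Since $\mathcal N$ has no rel, its zeros and poles are exactly the points of $A\cup B$, and all have odd order. For the same reason, (Q5) applied to $Z$ shows that the image $\bar N$ of $N$ lies in $A\cup B$.

As $2r\ge6$, there is at least one zero, and hence there are at least five poles. Name the parts so that **$A$ contains at least three poles**. Then $|A|\ge4$.

**Lemma 9.** *The set $A$ contains at most one point of $\bar N$, and some zero lies outside $\bar N$.*

*Proof.* First suppose $N=\{x_1,x_2\}$ is a fibre. The first claim is clear. If $x$ were the only zero, then $Y$ would have no marked points and $Z$ would range over the stratum component $\mathcal H^{hyp}(2r-4)$. So $\mathcal N$ would be geminal by (Q4). As in the proof of Lemma 6, this contradicts the survival of $\mathbf C$.

Otherwise $N$ maps injectively to the sphere. Set $\mu=0$ at unmarked regular points. Then $x\in\bar N$ if and only if $\mu(x_1)\ne\mu(x_2)$.

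Let $z$ be any zero, and let $y,y'$ be poles in the same part. We can deform in $\mathcal N$ so that the sphere contains a cylinder bounded on one side by a single loop at $z$, and folded on the other side along a segment from $y$ to $y'$. To construct such a sphere, start with one on which $y$ is absent and $z$ has order one less. Slit it along a saddle connection from $z$ to $y'$, and glue in a cylinder with a folded end. The deformation exists because genus zero strata with labelled singularities are connected.

Ignoring marked points, this cylinder lifts to two isometric simple cylinders $E_1,E_2$, with $y_i,y_i'$ on the midline of $E_i$. If $z$ is in the same part as $y$, then, with suitable labels, both boundary singularities of $E_i$ are $z_i$. Otherwise they are $z_1$ and $z_2$. Lemma 8 now gives two statements.

(i) *If a part contains two poles outside $\bar N$, then it contains no zero in $\bar N$.* Indeed, for a zero $z$ in that part, $2\mu(z_1)=2\mu(z_2)$.

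(ii) *If a part contains a pole $y\in\bar N$ and a pole $y'\notin\bar N$, then every zero $z$ lies in that part and in $\bar N$.* Say $y_1\in N$. This marked point cuts $E_1$ into two simple cylinders of half the height. If $z$ were in the other part, we would have
$$2(\mu(y_1)+\mu(z_i))=\mu(z_1)+\mu(z_2)\qquad(i=1,2).$$
Adding these gives $\mu(y_1)=0$, which is false. So $z$ is in the same part, and $\mu(z_2)=\mu(y_1)+\mu(z_1)>0$.

Recall that $A$ has at least three poles and $|\bar N|\le2$. If $A\cap\bar N$ contained a zero, then two poles of $A$ would lie outside $\bar N$, contradicting (i). By (ii), it then contains no pole either. So $\bar N\subset B$, which proves the first claim.

Suppose all zeros lie in $\bar N$. By (i), $B\setminus\bar N$ has at most one point. Since $|B|$ is even, $|B|=2$. All singularities of $Y$ are then among the four fixed points of $j_B$, and $Y/j_B$ has genus $r-2$. The corresponding quadratic double contains $\mathcal N$ and has dimension $2(r-1)=\dim\mathcal N$. So $\mathcal N$ is a quadratic double, hence geminal. This again contradicts the survival of $\mathbf C$. ∎

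**A second degeneration.** By Lemma 9, choose a zero $z\notin\bar N$ and poles $y,y'\in A\setminus\bar N$. Choose a closed disc in $\mathbb P^1$ whose interior contains these three points and which meets $A\cup B$ nowhere else. Let $R\subset Y$ be its preimage. We work on $X=Y[\varepsilon]$, which contains $R$ for small $\varepsilon$. If $z\in A$, then $R$ consists of two one-holed tori. If $z\in B$, it is one two-holed torus.

Let $c$ be a closed curve in $Y$ avoiding the preimage of $\bar N$. After perturbing $c$ off the zeros, the cycle $\frac14(c+\tau c-j_Ac-j_Bc)$ is dual to a vector of $T\mathcal N$. It has the same periods as $c$ on $T\mathcal N$. By (4), it equals $\pi c$ in $H_1(X)$.

Call $c$ *special* if it is a component of the preimage of a simple arc that joins two points of $(A\cup B)\setminus\bar N$ and avoids the rest of $A\cup B$. A special curve is reversed by $j_A$ or by $j_B$, so
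$$2\pi c=c+\tau c\in H_1(X;\mathbb Z). \tag{6}$$

The group $H_1(R;\mathbb Z)$ is generated by the special curves over two arcs $yy'$ and $y'z$ in the disc. By (6), $U'=\pi H_1(R;\mathbb C)$ is spanned by the full preimages of two curves on $Z$ that meet once. So $U'$ is a symplectic plane spanned by cycles in $R$.

Now let $y$ and $y'$ collide with $z$ inside the disc. The merged point has order at least $-1$, so the surfaces in $\mathcal N$ converge to a translation surface $Y_0$. It is the cover associated with parts of sizes $|A|-2\ge2$ and $|B|$. So it is connected, of genus $g(Y)-2$.

The surgery near $N$ can be performed along this whole path with one small $\varepsilon$. This gives a path in $\mathcal M$ converging to the connected surface $Y_0[\varepsilon]$, of genus $g-2$. Let $\mathcal M_0$ be the boundary subvariety given by (Q3).

The vanishing cycles are spanned by $H_1(R)$ and, if $z\in B$, an arc $s\subset R$ from $z_1$ to $z_2$. This arc agrees with the absolute class $\frac12(s+\tau s)$ on $T\mathcal N$ by symmetry, and on $U$ by Lemma 7. Hence $T\mathcal M_0$ is identified with the orthogonal complement of $U'$ in $P$. So $\mathcal M_0$ has rank $r-1$ and genus $2r-3$, and it is half-integral by induction.

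Closed curves $a,b$ in $X\setminus R$ are orthogonal to $U'$, so their bracket can be computed in $\mathcal M_0$. Therefore
$$\{a,b\}\in\tfrac12\mathbb Z\qquad\text{for all closed curves } a,b\subset X\setminus R. \tag{7}$$

It remains to see that special curves and closed curves in $X\setminus R$ generate $H_1(X;\mathbb Z)$. The surface $X\setminus R$ is connected. If $z\in A$, the claim follows from Mayer–Vietoris. If $z\in B$, we need one more generator, crossing each of the two circles of $\partial R$ once.

In that case, Lemma 9 gives a point $x\in A\setminus(\bar N\cup\{y,y'\})$. Take a special curve over an arc from $y$ to $x$ that crosses the boundary of the disc once. It crosses $\partial R$ at two points exchanged by $j_A$. The boundary of the disc has monodromy $j_B$, so $j_A$ exchanges the two circles of $\partial R$. This curve is therefore the required generator.

By (6) and (7), all brackets of generators lie in $\frac12\mathbb Z$. So $\mathcal M$ is half-integral in this last case too, and Theorem 1 follows from Proposition 3. ∎
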